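\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{definition}{Definition}
\newtheorem*{assumption}{A Priori Assumption}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Lin}{\mathcal{P}}
\newcommand{\SW}{\mathsf{W}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ol}{\overline}

\title[Nonuniqueness for the Forced Water Wave Problem]{Modulational Instability and Nonuniqueness for the Forced 2D Full Water Wave Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

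\begin{abstract}
We study periodic 2D gravity waves on an infinitely deep irrotational fluid, driven by a prescribed atmospheric pressure. The problem is critical under scaling for surfaces in $H^{3/2}$. For every $s<13/8$ and $\gamma<1/4$ we construct an arbitrarily small pressure, of the regularity that corresponds to $H^s$, under which two different $C^1$ solutions start from rest. Both surfaces are small in $H^s\cap C^{1,\gamma}$, and both satisfy the Taylor sign condition uniformly. Uniqueness for the forced problem therefore fails above the scaling regularity. The exponents $13/8$ and $1/4$ are those of the wave packets of the modulation approximation. The proof uses the Benjamin--Feir instability of a sequence of such packets, together with the energy method, to bring a perturbation from infinite to finite frequency in finite time.
\end{abstract}

\maketitle

\section{Introduction}

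A two dimensional water wave is a free surface $\Sigma(t)$ which bounds from above a region $\Omega(t)$ of ideal fluid in irrotational motion. We take the fluid to be infinitely deep, at rest at infinite depth, and $2\pi$-periodic in the horizontal variable $x$. Density and gravity are equal to one, there is no surface tension, and the atmosphere exerts a given pressure $p(x,t)$. The velocity $\mathbf v$ and the fluid pressure $\Pi$ then satisfy
\begin{equation}\label{Euler}
\begin{aligned}
&\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=(0,-1)-\nabla\Pi,\qquad \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0 &&\text{in }\Omega(t),\\
&\Pi=p &&\text{on }\Sigma(t),
\end{aligned}
\end{equation}
and $\Sigma(t)$ moves with the fluid. Let $\Sigma(t)$ be the graph of a function $\eta$ of mean zero, let $\psi$ be the trace of the velocity potential, and let $G(\eta)$ be the Dirichlet--Neumann operator. Then \eqref{Euler} takes the form \cite{Zakharov}
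\begin{equation}\label{Zak}
\eta_t=G(\eta)\psi,\qquad \psi_t+\eta+\frac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+p=0 .
\end{equation}
We regard $\psi$, $p$ and the second equation as defined modulo functions of $t$. The system is invariant under
\begin{equation}\label{Scaling}
(\eta,\psi,p)\mapsto(\lambda^{-1}\eta,\ \lambda^{-3/2}\psi,\ \lambda^{-1}p)(\lambda x,\lambda^{1/2}t),
\end{equation}
so the critical regularity of $\eta$ is $H^{3/2}$ in the Sobolev scale and Lipschitz in the H\"older scale.

The modulation approximation concerns wave packets of steepness $\epsilon$ and length $\epsilon^{-1}$. Zakharov \cite{Zakharov} found formally that for $p=0$ their envelopes obey a focusing cubic Schr\"odinger equation on the time scale $\epsilon^{-2}$. Totz and Wu \cite{TW} proved this, and Ifrim and Tataru \cite{IT} gave a second proof. The focusing sign is responsible for the Benjamin--Feir instability of periodic wave trains \cite{BF}. For the full equations in deep water this instability was established by Nguyen and Strauss \cite{NS} and by Berti, Maspero and Ventura \cite{BMV} at the level of the spectrum, and by Chen and Su \cite{CS} at the nonlinear level. All of these works describe smooth waves over long times.

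Here we use modulation to address the short time theory. For $p=0$, well-posedness in Sobolev spaces is due to Wu \cite{Wu}. The regularity required of $\eta$ has since been lowered to $s>2$ by Alazard, Burq and Zuily \cite{ABZ} and to $s=2$ by Hunter, Ifrim and Tataru \cite{HIT}. On the line it was lowered further to $s>15/8$ by Ai \cite{Ai} and to $s>7/4$ by Ai, Ifrim and Tataru \cite{AIT}. The estimates of \cite{AIT} are governed by the $L^2_t$ norm of a quantity which measures a quarter of a derivative of the slope in $BMO$. It is natural to ask whether the remaining distance to $s=3/2$ comes from the methods or from the equations.

Wave packets indicate an obstruction. A packet has Sobolev norm of order $\epsilon^{1/2}$. After \eqref{Scaling} its $H^s$ norm is $\lambda^{s-3/2}\epsilon^{1/2}$ and its time scale is $\lambda^{-1/2}\epsilon^{-2}$. Both can tend to zero precisely when $s<13/8$. Similarly, a packet can be both fast and small in $C^{1,\gamma}$ precisely when $\gamma<1/4$. We will prove (Theorem \ref{Main}) that uniqueness fails in the whole of this range:

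\medskip
\emph{For $3/2\le s<13/8$ and $\gamma<1/4$ there is an arbitrarily small pressure with
\begin{equation}\label{ForceClass}
\partial_t^lp\in L^1_tH^{s+(1-l)/2},\qquad l=0,1,2,
\end{equation}
for which \eqref{Zak} has two different $C^1$ solutions with zero initial data, both small in $C_t\bigl((H^s\cap C^{1,\gamma})\times H^{s+1/2}\bigr)$.}
\medskip

The slopes of these solutions lie in $L^q_tC^{1/4}$ for every $q<2$, just short of the control norm of \cite{AIT}. The condition $l=0$ in \eqref{ForceClass} is the one under which Duhamel's formula gives a solution of the linear problem in $C_t(H^s\times H^{s+1/2})$. The conditions $l=1,2$ say that a time derivative of $p$ costs half a space derivative, as it does for a free wave. They exclude parametric excitation of short waves by a rapidly oscillating pressure, and when $s$ is large the estimates of \S\ref{SecRemainder} show that small solutions in this class are unique. Moreover $-\partial_y\Pi$ stays close to $1$ on both surfaces, so there is no Rayleigh--Taylor instability. We know of no earlier example of nonuniqueness for water waves under the Taylor sign condition. Our construction does need the pressure. It does not decide uniqueness for $p=0$, nor for $13/8\le s\le 7/4$.

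The theorem is an analogue of the forced nonuniqueness theorems of Vishik \cite{Vishik} for the Euler equations and of Albritton, Bru\'e and Colombo \cite{ABC} for the Navier--Stokes equations. From these we take the idea of using the force to sustain an unstable flow. Their flows are self-similar, and so are at best critical; ours are subcritical. Rescaled modulation approximations were used to prove failure of uniform continuity by Christ, Colliander and Tao \cite{CCT}. Passing a solution from one frequency to the next on shrinking time intervals is a classical device for linear equations, see Colombini, Jannelli and Spagnolo \cite{CJS}; a related cascade for the Navier--Stokes equations is in Coiculescu and Palasek \cite{CP}.

The proof is organized in stages indexed by $\lambda=2^j$, with $j$ decreasing as time increases. In each stage the pressure creates a wave packet in the first solution, and removes it once the difference of the two solutions has grown to a prescribed size. We never identify the profile of this difference. Instead, an energy estimate shows that after amplification a substantial part of it lies at frequencies bounded by a fixed power of $\lambda$. A weak auxiliary wave can then couple it to the unstable modes of the next packet, at the cost of another fixed power of $\lambda$. Since the packet amplifies faster than any power of $\lambda$, the process can be repeated. The equations are derived in \S\ref{SecEq}, the packet is built in \S\ref{SecPacket}, and the energy estimate is proved in \S\ref{SecRemainder}. One stage is carried out in \S\ref{SecStage}, and the stages are assembled in \S\ref{SecMain}.

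\section{Derivation of the Main Equations}\label{SecEq}

We study each stage in the units in which its carrier has wave number one, that is, on $\T_\lambda=\mathbb R/2\pi\lambda\mathbb Z$ with $\lambda=2^j$. Sobolev norms are taken with respect to Lebesgue measure, $\langle f\rangle$ is the mean of $f$, and constants $C$ never depend on $\lambda$. Let $H$ be the multiplier $-i\operatorname{sgn}k$, so that $H\partial_\alpha=|D|$. Put $P=\frac12(I-iH)$ and $\ol P=I-P$, and let $P_0$ be the projection onto frequencies $k<0$. A function is \emph{holomorphic} if its frequencies satisfy $k\le0$. In the commutator $[P,f]g$ the output frequency never exceeds that of $f$ in absolute value. Hence
\begin{equation}\label{Hankel}
\|[P,f]g\|_{H^s}\le C\|f\|_{H^s}\|g\|_{H^1},\qquad s\ge0.
\end{equation}
If $g$ is holomorphic with mean zero, then $P[f\ol g]=[P,f]\ol g$ and $P[fg]=fg+[P,f]g$.

We use the holomorphic coordinates of \cite{HIT}. Thus $Z=\alpha+W=x+iy$ is the conformal parametrization of $\Sigma(t)$ and $Q$ is the trace of the complex potential. Both $W$ and $Q$ are holomorphic, $x_\alpha>0$, and we normalize by
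\begin{equation}\label{Normal}
\Re\langle W\rangle=0,\qquad\langle yx_\alpha\rangle=0 .
\end{equation}
Set $R=Q_\alpha/Z_\alpha$, $Y=1-1/Z_\alpha$ and $J=|Z_\alpha|^2$. The functions $R$ and $Y$ are holomorphic with mean zero. We write $\pp=p(x(\alpha,t),t)$, and in formulas in the variable $\alpha$ we also evaluate $p_x$ and $p_{xx}$ at $x(\alpha,t)$. The kinematic condition and Bernoulli's law read
\begin{gather}
\Im(Z_t\ol Z_\alpha)+\Im Q_\alpha=0,\label{Kin}\\
\Re(Q_t-RZ_t)+\tfrac12|R|^2+y+\pp=0,\label{Ber}
\end{gather}
the latter modulo functions of $t$. For $p=0$ the next formulas are those of \cite{HIT}.

\begin{proposition}\label{Formulas}
Let $(W,Q)$ solve \eqref{Kin}-\eqref{Ber}. Define $D_t=\partial_t+b\partial_\alpha$ and
\begin{gather}
b=2\Re(R-P[R\ol Y]),\qquad a=2\Im P[R\ol R_\alpha],\qquad \A=1+a-|D|\pp-p_xy_\alpha,\label{baA}\\
M=2\Re\bigl((1-\ol Y)R_\alpha\bigr)-b_\alpha=2\Re P[R\ol Y_\alpha-\ol R_\alpha Y].\label{Mdef}
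\end{gather}
Then
\begin{gather}
D_tZ=\ol R,\qquad D_tR-i+p_x=-i\A(1-Y),\label{ZR}\\
D_tY+J^{-1}R_\alpha=(1-Y)M,\qquad D_t\log J=M-b_\alpha,\label{Yeq}\\
\partial_\alpha D_tR=i\A Y_\alpha-i(1-Y)a_\alpha-S,\quad S=2(1-Y)\bigl(P[p_{xx}x_\alpha^2]+[P,p_x]x_{\alpha\alpha}\bigr).\label{Req}
\end{gather}
\end{proposition}

\begin{proof}
The operator $2\Re\ol P$ is the identity on real functions, and it annihilates holomorphic functions with imaginary mean. By \eqref{Kin} the function $\ol R(1-Y)-Z_t/Z_\alpha$ is real, and applying $2\Re\ol P$ identifies it with $b$. This gives $D_tZ=\ol R$, hence $D_tZ_\alpha=\ol R_\alpha-b_\alpha Z_\alpha$, which is \eqref{Yeq}. The derivative of \eqref{Ber} says that $iZ_\alpha(D_tR-i+p_x)$ is real. This function equals
$$i(R_tZ_\alpha-Z_tR_\alpha-iW_\alpha)+i\ol RR_\alpha+1+i\pp_\alpha-p_xy_\alpha,$$
and applying $2\Re\ol P$ identifies it with $\A$. Equivalently, $D_tR=iY-(1-Y)(ia+2P\pp_\alpha)$. We differentiate this and use $2Px_{\alpha\alpha}=Z_\alpha^2Y_\alpha$ to obtain \eqref{Req}.
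\end{proof}

From \eqref{ZR} we also obtain the local formulas
\begin{equation}\label{Local}
b=\frac{\ol R-Z_t}{Z_\alpha},\qquad \g:=\frac{\A}{J}=\frac{1-\Im D_tR}{x_\alpha},\qquad \pp_\alpha=-\Re(Z_\alpha D_tR)-y_\alpha .
\end{equation}
On the surface, $-\partial_y\Pi=x_\alpha\g$.

We need only the classical local theory. If $p$ and the data are smooth, with $x_\alpha>0$ and $\A>0$, then there is a unique smooth solution. It continues as long as $(W,R)$ is bounded in $H^5\times H^{9/2}$ and $x_\alpha$, $\A$ are bounded away from zero. For $p=0$ see \cite{Wu} and \cite[Theorem 1]{HIT}. A smooth pressure does not affect the proof: by \eqref{Req} it only changes the real coefficient $\A$ and adds the term $S$, which is bounded in $H^{m-1/2}$ when $W$ is bounded in $H^{m+1/2}$. So the energy $\int J\A|\partial_\alpha^mY|^2+\Im(\partial_\alpha^mR\,\partial_\alpha^{m+1}\ol R)\,d\alpha$ obeys the usual tame Gronwall inequality for each $m\ge4$, and solutions of \eqref{ZR} are obtained by vanishing viscosity. A sharper form of this computation is given in \S\ref{SecRemainder}.

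Any motion of the surface is produced by some pressure. Indeed, let $W^\circ(\alpha,t)$ be smooth and holomorphic, with mean zero and $|W^\circ_\alpha|<1$. Put $W=W^\circ+iy_0(t)$, where $y_0=-\langle\Im W^\circ\,\Re W^\circ_\alpha\rangle$. Then \eqref{Normal} holds, so $\Im(Z_t\ol Z_\alpha)$ has mean $\frac d{dt}\langle yx_\alpha\rangle=0$, and \eqref{Kin} is solved by
\begin{equation}\label{Driven}
Q_\alpha=-W^\circ_t-2iP_0\Im(W_t\ol W_\alpha).
\end{equation}
Now \eqref{Ber} defines $\pp$, and hence $p(x,t)$. We call this solution the \emph{flow generated by} $W^\circ$. Both the flow and its pressure vanish on any time interval on which $W^\circ$ does.

Let $(W,Q)$ be such a flow, and let $(\tilde W,\tilde Q)$ be a second smooth solution with the same pressure $p(x,t)$. For any quantity $f$ we write $\Delta f=\tilde f-f$, and we put $w=\Delta W$, $q=\Delta Q$, $r=\Delta R$. The \emph{remainder} is $d=(w,r)$, measured by
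$$\|d\|_m=\|w\|_{H^{m+1}}+\|r\|_{H^{m+1/2}} .$$

\begin{assumption}
On the time interval under consideration, for a small absolute constant $c_*$,
\begin{equation}\label{Apriori}
\|(W_\alpha,R,p_x,p_{xt})\|_{H^{10}}\le c_*,\qquad\|d\|_5\le c_* .
\end{equation}
\end{assumption}

Lower bounds for the remainder will come from the symplectic structure. Define the normal displacement $n=\Im(w\ol Z_\alpha)$ and the good unknown $\phi=\Re(q-Rw)$. For a complex valued pair $v=(n',\phi')$ with $\langle n'\rangle=0$, set
$$\Lin v=\bigl(n'_t+(bn')_\alpha-|D|\phi',\ \phi'_t+b\phi'_\alpha+\g n'\bigr),\qquad\omega(d,v)=\int n\phi'-\phi n'\,d\alpha .$$
Since $q_\alpha=Rw_\alpha+\tilde Z_\alpha r$, Poincar\'e's inequality gives
\begin{equation}\label{PairBound}
|\omega(d,v)|\le C\lambda\|d\|_4\|v\|_{L^2}.
\end{equation}

\begin{lemma}\label{Pairing}
Suppose \eqref{Apriori} holds. Then $\|\Lin(n,\phi)\|_{L^2}\le C\|d\|_4^2$, modulo a function of $t$ in the second component, and
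$$\frac d{dt}\omega(d,v)=\omega(d,\Lin v)+O\bigl(\|d\|_4^2\|v\|_{L^2}\bigr).$$
\end{lemma}

\begin{proof}
Write $\simeq$ for equality up to $O(\|d\|_4^2)$ in $L^2$, and note that $\|w_t\|_{H^1}\le C\|d\|_4$ by \eqref{ZR}. The difference of the two equations \eqref{Kin} gives $n_t-\partial_\alpha\Im(w\ol Z_t)+\Im q_\alpha\simeq0$. Since $\ol Z_t=R-b\ol Z_\alpha$, this is $n_t+(bn)_\alpha\simeq-\Im(q-Rw)_\alpha=|D|\phi$. The difference of the two equations \eqref{Ber} gives
$$\Re\bigl(q_t-Rw_t+(\ol R-Z_t)r+(p_x-i)w\bigr)\simeq0 .$$
Here $(\ol R-Z_t)r\simeq b(q_\alpha-Rw_\alpha)$. Thus $D_t\phi+\Re((D_tR-i+p_x)w)\simeq0$, which by \eqref{ZR} is $D_t\phi+\g n\simeq0$. The last assertion follows by integration by parts.
\end{proof}

\section{The Multiscale Construction}\label{SecPacket}

Fix $0<\beta<\kappa<1/4$, and for large $\lambda$ let
\begin{equation}\label{Param}
\epsilon=\lambda^{-\kappa},\qquad\delta=\epsilon\lambda^{-\beta},\qquad\e=\epsilon\delta^{-1/2}=\lambda^{-(\kappa-\beta)/2},\qquad t_*=\epsilon^{-2}\log^2\lambda .
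\end{equation}
Our packet will have steepness $\epsilon$, length $\delta^{-1}$, Sobolev norm $O(\e)$ and duration at most $t_*+2$. We also construct an accurate approximate solution of $\Lin v=0$ which decays exponentially. By Lemma \ref{Pairing}, a remainder whose pairing with it is not too small has to grow.

\subsection{A Decaying Perturbation of the Stokes Wave}

The small Stokes waves of period $2\pi$ form an analytic family (see \cite{BMV}). In our variables there are holomorphic functions $\SW(\theta,\varrho)=i\varrho e^{-i\theta}+O(\varrho^2)$ of mean zero, analytic in $\varrho$ with values in every $H^k$, and speeds $c(\varrho)=1+O(\varrho^2)$, such that $(\SW,c(\varrho)\SW)$ evaluated at $\theta=\alpha-c(\varrho)t$ solves \eqref{Kin}-\eqref{Ber} with $p=0$. After an analytic change of the parameter $\varrho$ we may assume
\begin{equation}\label{Action}
\langle\Im(\SW_\theta\ol\SW)\rangle=-\varrho^2 .
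\end{equation}
From now on $c=c(\epsilon)$ and $\theta=\alpha-ct$, and the subscript $S$ refers to the Stokes wave with $\varrho=\epsilon$. In the variables $(\theta,t)$ the equation $\Lin_Sv=0$ is $v_t=\mathcal L_\epsilon v$, where
$$\mathcal L_\epsilon=\begin{pmatrix}\partial_\theta\circ(c-b_S)&|D|\\-\g_S&(c-b_S)\partial_\theta\end{pmatrix}.$$
For $0\le\mu<1$, the operator $\mathcal L_{\mu,\epsilon}=e^{-i\mu\theta}\mathcal L_\epsilon e^{i\mu\theta}$ on $2\pi$-periodic functions is affine in $\mu$. It therefore extends to an analytic family $H^{k+1}\to H^k$ near $(\mu,\epsilon)=(0,0)$, where $0$ is an isolated eigenvalue of algebraic multiplicity four. We use the following part of the main theorem of \cite{BMV}.

\begin{theorem}[Berti, Maspero and Ventura \cite{BMV}]\label{BMVthm}
Let $\mu=\epsilon\nu$ with $\frac12\le\nu\le2$, and let $\Gamma(\nu)=\frac\nu8\sqrt{8-\nu^2}$. As $\epsilon\to0^+$, the four eigenvalues of $\mathcal L_{\mu,\epsilon}$ near zero are
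$$\tfrac i2\mu\pm\epsilon^2\Gamma(\nu)+O(\epsilon^3)\qquad\text{and}\qquad\pm i\sqrt\mu+O(\epsilon).$$
\end{theorem}

Below, $|\alpha-t/2|$ denotes distance in $\T_\lambda$.

\begin{lemma}\label{Mode}
For large $\lambda$ there is a complex solution $v_S$ of $\Lin_Sv_S=0$ on $\T_\lambda\times[0,\infty)$, of mean zero, such that $\|v_S(0)\|_{L^2}\ge\lambda^{-2}$ and, for all $k$ and $N$,
\begin{equation}\label{ModeBound}
|\partial_\alpha^kv_S(\alpha,t)|\le C_{k,N}\,e^{-\epsilon^2t/8}(1+\epsilon|\alpha-t/2|)^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
By analytic perturbation theory \cite{Kato}, the spectral subspace of the four eigenvalues has a basis of smooth functions depending analytically on $(\mu,\epsilon)$. Let $L(\mu,\epsilon)$ be the matrix of $\mathcal L_{\mu,\epsilon}$ in this basis, and put
$$\Lambda=\tfrac i2\epsilon\nu+\epsilon^2z,\qquad F(\epsilon,\nu,z)=\det(\Lambda-L(\epsilon\nu,\epsilon)).$$
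The Taylor coefficients of $F$ in $\epsilon$ are polynomials in $(\nu,z)$. For real $\nu\in[\frac12,2]$, Theorem \ref{BMVthm} gives $F=\epsilon^5\nu(z^2-\Gamma(\nu)^2)+o(\epsilon^5)$. Hence $\epsilon^{-5}F$ is analytic. By the implicit function theorem it has a zero $z(\nu,\epsilon)=-\Gamma(\nu)+O(\epsilon)$, analytic near $(\nu,\epsilon)=(1,0)$. Since $\Gamma(1)>1/4$, we have $\Re z\le-1/4$ for $\nu$ in a fixed interval $U$ around $1$.

The columns of the adjugate of $\Lambda-L$ lie in the kernel of $\Lambda-L$. Its trace is $\epsilon^{-2}\partial_zF$, which is comparable to $\epsilon^3$. Fix $\zeta\in C_c^\infty(U)$ equal to $1$ near $1$, and a point $\nu_0\in(\epsilon\lambda)^{-1}\mathbb Z$ with $\zeta(\nu_0)=1$. One of the columns then gives functions $f_\nu(\theta)$ with $\mathcal L_{\epsilon\nu,\epsilon}f_\nu=\Lambda f_\nu$ and $\|f_{\nu_0}\|_{L^2}\ge\epsilon^3/C$, all of whose derivatives in $(\nu,\theta)$ are bounded uniformly in $\epsilon$. Define
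$$v_S=\frac1{\epsilon\lambda}\sum_{\nu\in(\epsilon\lambda)^{-1}\mathbb Z}\zeta(\nu)\,e^{\Lambda t+i\epsilon\nu\theta}f_\nu(\theta).$$
The terms have mean zero and are orthogonal in $L^2(\T_\lambda)$, which gives the lower bound. The exponent equals $i\epsilon\nu(\alpha-t/2)+\epsilon^2t\,(z-i\nu(c-1)/\epsilon)$. Poisson summation and integration by parts in $\nu$ now give \eqref{ModeBound}, since the powers of $\epsilon^2t$ that appear are absorbed by $e^{-\epsilon^2t/8}$.
\end{proof}

\subsection{The Wave Packet}

Cutting off a Stokes wave creates a mean flow which decays only algebraically. We choose the cutoff so that this flow is negligible where $v_S$ is concentrated. Let $X=\delta(\alpha-t/2)$, a variable of period $\ell=2\pi\lambda\delta\to\infty$.

\begin{lemma}\label{Cutoff}
Given $N$, for all large $\lambda$ there is a real function $\chi(X)$, equal to $1$ for $|X|\le2$, such that $\partial_X^iH(\chi^2)'(0)=0$ for $0\le i<N$. Its support and all its derivatives are bounded independently of $\lambda$.
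\end{lemma}

\begin{proof}
The kernel of $H$ is $\ell^{-1}\cot(\pi X/\ell)$. So if $f$ has compact support and is constant near $0$, then as $\ell\to\infty$ the number $\partial_X^iHf'(0)$ converges to a fixed nonzero multiple of $\int X^{-i-1}f'\,dX$. These $N$ limiting functionals are linearly independent on $C_c^\infty(2,3)$. Fix $\chi_0\in C_c^\infty(\mathbb R)$, nonnegative and equal to $1$ on $[-1,1]$. On $\chi_0(X/X_*)^2$ the functionals are $O(1/X_*)$. Fix $X_*\ge3$ sufficiently large. Then for all large $\ell$ there is an $f$ in a fixed $N$-dimensional subspace of $C_c^\infty(2,3)$, with $|f|\le\frac12$, such that $\chi=(\chi_0(X/X_*)^2+f)^{1/2}$ has the required properties.
\end{proof}

Fix a smooth function $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0\le t_1\le t_*$, the \emph{wave packet} is the flow on $[-1,t_1+1]$ generated by
$$W^\circ=\vartheta(t+1)\,\vartheta(t_1+1-t)\,P_0\bigl[\SW(\alpha-ct,\epsilon\chi(X))\bigr].$$
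Its restriction to $t\le t_1$ is the same as for any larger value of $t_1$. For any flow we write
$$\m(t)=\|M\|_{H^1}+\|D_t\A\|_{H^1}.$$

\begin{proposition}\label{Packet}
Let $N\ge2$. For all $k,l$ the wave packet satisfies
\begin{equation}\label{PacketSize}
\|\partial_t^l(W_\alpha,Q_\alpha,R,p_x)\|_{H^k}+\m\le C\e,\qquad\|W_\alpha\|_{W^{k,\infty}}\le C\epsilon .
\end{equation}
For $0\le t\le t_1$ we have moreover
\begin{equation}\label{PacketPlateau}
\|\partial_t^lp_x\|_{H^k}+\m\le C\epsilon^2\e,\qquad\|\Lin v_S\|_{L^2}\le C\lambda^{1-\beta N}.
\end{equation}
The constants depend only on $k,l,N,\kappa,\beta$.
\end{proposition}

\begin{proof}
Write $O_i$ for a function all of whose derivatives in $(\alpha,t)$ are $O(\epsilon^i)$ in $L^\infty$ and $O(\epsilon^i\delta^{-1/2})$ in $L^2$. Let $f(\theta,X)$ be smooth and compactly supported in $X$, with zero mean in $\theta$. By the decay of the Fourier transform in $X$, the operator $P_0$ acts on $f(\alpha-ct,X)$ as the projection onto negative $\theta$-frequencies, up to $O(\delta^\infty)$ in every Sobolev norm; compare \cite[\S3.2]{TW}. Hence $W^\circ=O_1$, and \eqref{PacketSize} follows from \eqref{Driven}, \eqref{Local}, \eqref{baA} and \eqref{Mdef}.

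Now let $0\le t\le t_1$, and abbreviate $\SW=\SW(\theta,\epsilon\chi(X))$. We omit errors $O(\delta^\infty)$. Then
$$W_\alpha=\SW_\theta+\delta\SW_X,\qquad W^\circ_t=-c\SW_\theta-\tfrac\delta2\SW_X,\qquad\Im(W^\circ_t\ol W_\alpha)=-\delta(c-\tfrac12)\Im(\SW_\theta\ol\SW_X).$$
By \eqref{Action} the $\theta$-mean of $\Im(\SW_\theta\ol\SW_X)$ is $-\frac12\epsilon^2(\chi^2)'$. In particular $y_0'=-\langle\Im(W^\circ_t\ol W_\alpha)\rangle$ is $O(\delta^\infty)$, and \eqref{Driven} becomes
\begin{equation}\label{Qpacket}
Q_\alpha=c\SW_\theta+\tfrac\delta2\SW_X+\delta\epsilon^2f(\theta,X)-i\delta\epsilon^2(c-\tfrac12)P_0(\chi^2)' .
\end{equation}
Here $f$ has bounded derivatives and vanishes wherever $\chi$ is locally constant. Since $\delta\le\epsilon$, the last two terms are $O_3$.

\textbf{Step 1.} We estimate the pressure. By \eqref{Local}, $-\pp_\alpha$ is an analytic function of $W_\alpha,W_t,Q_\alpha$ and their first derivatives, with linear part $\Re(Q_{\alpha t}-iW_\alpha)$. The terms without a factor $\delta$ would cancel if $c$ were replaced by $c(\epsilon\chi)=c+O(\epsilon^2)$, so their sum is $O_3$. The nonlinear terms with a factor $\delta$ are $O_3$ as well. The remaining linear terms are $-\delta\Re\bigl((c\partial_\theta+i)\SW_X\bigr)+O_3$. This is $O_3$ because $\partial_\theta+i$ annihilates $e^{-i\theta}$. Hence $\pp_\alpha=O_3$, and the bound for $p_x$ follows by the chain rule.

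\textbf{Step 2.} We estimate $\m$. We have $R=Y+O_2$ and $R_t=iR+O_2$. The last expression in \eqref{Mdef} vanishes when $R=Y$, and $R_t\ol R_\alpha+R\ol R_{\alpha t}$ vanishes when $R_t=iR$. So $M$ and $a_t$ are $O(\epsilon^2\e)$ in $H^1$. The same holds for $ba_\alpha$, and by Step 1 for the other terms of $D_t\A$.

\textbf{Step 3.} We compare $\Lin$ with $\Lin_S$. For $|X|\le1$ the functions $W_\alpha,W_t,Q_\alpha$ agree with those of the Stokes wave, apart from the last term of \eqref{Qpacket}. By Lemma \ref{Cutoff}, this term and its derivatives in $(\alpha,t)$ are $O((\delta+|X|)^N)$. The coefficients are bounded for $|X|\ge1$, so \eqref{Local} gives
$$|b-b_S|+|\partial_\alpha(b-b_S)|+|\g-\g_S|\le C\delta^N(1+|\alpha-t/2|)^N$$
on all of $\T_\lambda$. With \eqref{ModeBound} we conclude that $|\Lin v_S|\le C(\delta/\epsilon)^N=C\lambda^{-\beta N}$.
\end{proof}

\section{Estimates of the Remainder}\label{SecRemainder}

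The cubic energy estimates of \cite{TW} and \cite{HIT} allow growth at the rate $C\epsilon^2$ at every frequency. That is too much for our purpose, since it would let the high frequencies left over from earlier stages outgrow the instability. We show instead that the top order norm grows only at the rate $\m$, up to lower order terms. The use of a power of $J$ as a weight follows \cite{HIT}.

Throughout this section \eqref{Apriori} holds and $m\in\{4,5\}$. We put
$$\yy=\partial_\alpha^m\Delta Y,\qquad\rr=\partial_\alpha^mr,\qquad\mathrm{Err}=\|d\|_{m-1/2}+\|d\|_m^2 .$$

\subsection{The Equations for the Remainder}

\begin{lemma}\label{TopOrder}
We have
\begin{equation}\label{TopEq}
\tilde D_t\yy+\tilde J^{-1}\rr_\alpha=\mu_1\yy+f_1,\qquad\tilde D_t\rr-i\tilde\A\yy=\mu_2\rr+f_2,
\end{equation}
where $\|f_1\|_{L^2}+\|f_2\|_{H^{1/2}}\le C\,\mathrm{Err}$ and
$$\mu_1=-mb_\alpha-M+2i\Im\bigl((1-\ol Y)R_\alpha\bigr),\qquad\mu_2=-(m+1)b_\alpha-M.$$
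\end{lemma}

\begin{proof}
We write $\approx_\tau$ for equality up to $O(\mathrm{Err})$ in $H^\tau$. We use \eqref{Hankel} and the standard bound $\|[\partial_\alpha^k,f]g_\alpha\|_{H^\tau}\le C\|f\|_{H^{k+\tau}}\|g\|_{H^{k+\tau}}$ for $k\ge3$, $\tau\in\{0,\frac12\}$. In each of the expressions $P[\,\cdot\,]$ in \eqref{baA} and \eqref{Mdef}, the conjugated factor is needed only in $H^1$. Hence
\begin{gather*}
\partial_\alpha^m\Delta b\approx_{1/2}2\Re\bigl((1-\ol Y)\rr\bigr),\qquad\partial_\alpha^m\Delta a\approx_{1/2}2\Im(\ol R_\alpha\rr),\qquad\partial_\alpha^m\Delta M\approx_0-2\Re(\ol R_\alpha\yy),\\
\|(\Delta b,\Delta a)\|_{H^m}+\|(\Delta Y,\Delta M,\Delta\A,\Delta S)\|_{H^{m-1/2}}\le C\|d\|_{m-1/2}.
\end{gather*}
The difference of the two equations \eqref{Yeq} is
$$\tilde D_t\Delta Y+Y_\alpha\Delta b+\tilde J^{-1}r_\alpha+R_\alpha\Delta(|1-Y|^2)=-\tilde M\Delta Y+(1-Y)\Delta M .$$
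After applying $\partial_\alpha^m$ we obtain
$$\tilde D_t\yy+mb_\alpha\yy+\tilde J^{-1}\rr_\alpha-2R_\alpha\Re\bigl((1-\ol Y)\yy\bigr)\approx_0-M\yy-2(1-Y)\Re(\ol R_\alpha\yy).$$
The terms containing $\ol\yy$ cancel, which leaves the first equation. Applying $\partial_\alpha^{m-1}$ to the difference of the two equations \eqref{Req} gives
$$\tilde D_t\rr+mb_\alpha\rr+2R_\alpha\Re\bigl((1-\ol Y)\rr\bigr)\approx_{1/2}i\tilde\A\yy-2i(1-Y)\Im(\ol R_\alpha\rr).$$
Here the terms containing $\ol\rr$ cancel, and \eqref{Mdef} yields the second equation.
\end{proof}

\subsection{The Energy Inequality}

\begin{proposition}\label{Energy}
Suppose \eqref{Apriori} holds on an interval $I$, and let $t,t'\in I$.
\begin{enumerate}
\item For $m=4,5$ we have $\|d(t)\|_m\le Ce^{C|t-t'|}\|d(t')\|_m$.
\item If $|I|\le\lambda$, $\int_I\m\,dt\le1$ and $\sup_I\|d\|_5\le\lambda^{-1}$, then
$$\|d(t)\|_5\le C\|d(t')\|_5+C\lambda^2\sup_I\|d\|_4 .$$
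\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varpi=J^{-m-1/2}$, $e_1=\varpi^2\tilde J\tilde\A|\yy|^2$ and $e_2=\varpi^2\Im(\rr\ol\rr_\alpha)$. Define
$$\mathcal E=\int e_1+e_2-\varpi^2Jb_\alpha\Im(\rr\ol\yy)+|w|^2+|r|^2\,d\alpha .$$
Since $\rr$ is holomorphic, $\int\Im(\rr\ol\rr_\alpha)=\||D|^{1/2}\rr\|_{L^2}^2$. We also have $|\int f\,\Im(\rr\ol\rr_\alpha)|\le C\|f\|_{H^1}\|\rr\|_{H^{1/2}}^2$. So $\mathcal E$ is comparable to $\|d\|_m^2$ when $c_*$ is small.

Write $\equiv$ for equality up to $O(\m\|d\|_m^2+\|d\|_m\mathrm{Err})$. By the equations, the functions $\tilde b_\alpha$, $\tilde D_t\tilde J$, $\tilde D_t\tilde\A$, $\tilde D_t\varpi$ differ from $b_\alpha$, $D_tJ$, $D_t\A$, $D_t\varpi$ by $O(\|d\|_m)$ in $H^1$. By \eqref{Yeq}, $D_t\log\varpi^2=(2m+1)(b_\alpha-M)$. The first equation of \eqref{TopEq} therefore gives
\begin{align*}
\frac d{dt}\int e_1&\equiv\int\bigl(D_t\log(\varpi^2J\A)+b_\alpha+2\Re\mu_1\bigr)e_1-2\varpi^2\tilde\A\,\Re(\yy\ol\rr_\alpha)\\
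&\equiv\int b_\alpha e_1-2\varpi^2\tilde\A\,\Re(\yy\ol\rr_\alpha).
\end{align*}
With $u=\varpi\rr$ we have $e_2=\Im(u\ol u_\alpha)$ and $\frac d{dt}\int e_2=2\int\Im(\tilde D_tu\,\ol u_\alpha)$. Since $\|\rr\|_{L^2}\le C\,\mathrm{Err}$, the second equation of \eqref{TopEq} gives
\begin{align*}
\frac d{dt}\int e_2&\equiv\int\bigl(D_t\log\varpi^2+2\mu_2\bigr)e_2+2\varpi^2\tilde\A\,\Re(\yy\ol\rr_\alpha)\\
&\equiv\int-b_\alpha e_2+2\varpi^2\tilde\A\,\Re(\yy\ol\rr_\alpha).
\end{align*}
In the derivative of the third term of $\mathcal E$, only the principal parts of \eqref{TopEq} contribute:
$$\frac d{dt}\int\varpi^2Jb_\alpha\Im(\rr\ol\yy)\equiv\int\varpi^2Jb_\alpha\bigl(\tilde\A|\yy|^2-\tilde J^{-1}\Im(\rr\ol\rr_\alpha)\bigr)\equiv\int b_\alpha(e_1-e_2).$$
Finally $\frac d{dt}\int|w|^2+|r|^2\equiv0$ by \eqref{ZR}. All the displayed terms cancel, and we arrive at
$$\Bigl|\frac{d\mathcal E}{dt}\Bigr|\le C(\m+\|d\|_m)\mathcal E+C\|d\|_m\|d\|_{m-1/2}.$$
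Since $\m\le C$, this proves (1). For $m=5$, interpolation bounds the last term by $C\lambda^{-1}\mathcal E+C\lambda^3\|d\|_4^2$, and Gronwall's inequality gives (2).
\end{proof}

\section{Amplification of the Remainder}\label{SecStage}

Let $\sigma_j=2^{-j^2}$. With $\lambda=2^j$ we have $\sigma_{j-1}=\frac12\lambda^2\sigma_j$, and both numbers are $O(\lambda^{-\infty})$.

\begin{definition}
A smooth state $d=(\tilde W,\tilde R)$ on $\T_\lambda$, normalized by \eqref{Normal} and regarded as a perturbation of the rest state, is $j$-\textbf{admissible} if
$$\lambda^{-1}\sigma_j\le\|d\|_4\le\lambda\sigma_j,\qquad\|d\|_5\le\lambda^3\sigma_j .$$
\end{definition}

Our goal is to find a pressure which turns a given $j$-admissible state into a $(j-1)$-admissible one, and which takes the rest state to the rest state.

\subsection{Transfer Between Frequencies}

Fix a nonnegative $\hh_0\in C_c^\infty(-1,1)$ of integral one. A \emph{transfer flow} is a flow on $[-2,-1]$ generated by $W^\circ=2i\varepsilon P_0h$, where
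$$\varepsilon=\pm\lambda^{-K_2},\qquad h=\hh(t)\cos k\alpha\ \text{ or }\ \hh(t)\sin k\alpha,\qquad\hh(t)=\hh_0(\lambda^{K_1}(t-t_0)).$$
Here $k\in\lambda^{-1}\mathbb Z$, $0<k\le\lambda^{K_1}$, and $|t_0+\frac32|\le\frac14$. The absolute constants $K_1,K_2$ are fixed in the next proof. We take $K_2$ so large in terms of $K_1$ that
\begin{equation}\label{TransferSize}
\|\partial_t^l(W_\alpha,Q_\alpha,R,p_x)\|_{H^{10}}\le\lambda^{-1},\qquad l\le2 .
\end{equation}

\begin{lemma}\label{Transfer}
There is an absolute constant $B$ such that the following holds for large $j$. Let $d(-2)$ be $j$-admissible, and let $v=(n',\phi')$ satisfy
\begin{equation}\label{TestHyp}
\langle n'\rangle=0,\qquad\|v\|_{H^1\times H^{3/2}}\le\lambda,\qquad\|v-\langle v\rangle\|_{L^2\times H^{1/2}}\ge\lambda^{-3}.
\end{equation}
Then there are a transfer flow and a point $\alpha_0$ such that
$$|\omega(d(-1),v(\cdot-\alpha_0))|\ge\lambda^{-B}\sigma_j .$$
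\end{lemma}

\begin{proof}
In this proof $K$ denotes absolute exponents, which may increase from line to line. By \eqref{TransferSize} and Proposition \ref{Energy}(1), for any transfer flow the second solution exists on $[-2,-1]$, with $\|d\|_5\le C\lambda^3\sigma_j$.

\textbf{Step 1.} We select two Fourier modes. At $t=-2$ we have $n=\Im w$ and $\phi_\alpha=\Re(r+w_\alpha r)$, and $\langle n\rangle=O(\|d\|_4^2)$ by \eqref{Normal}. Admissibility and interpolation give $\|d\|_0\ge\lambda^{-K}\sigma_j$. Frequencies above a large power of $\lambda$ contribute negligibly to this norm, and the number of the others is a power of $\lambda$. Since $(n,\phi)$ is real, there is a frequency $0<k_1\le\lambda^K$ at which its Fourier coefficient is at least $\lambda^{-K}\sigma_j$ in size. In the same way, $v$ has a coefficient of size at least $\lambda^{-K}$ at a frequency $0<|k_2|\le\lambda^K$. Replacing $v$ by $\ol v$ if necessary, we may assume $k_2>0$.

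Let $(n^0,\phi^0)$ solve the free system $n_t=|D|\phi$, $\phi_t=-n$ with data $(n,\phi)(-2)$, and let $(n_1,\phi_1)(t)$ be its coefficient at $k_1$. Let $v^\sharp=(n^\sharp,\phi^\sharp)=(n_2,\phi_2)(t)e^{ik_2\alpha}$ be the free solution which equals the $k_2$ component of $v$ at $t=-1$. Thus $\dot n_i=k_i\phi_i$ and $\dot\phi_i=-n_i$.

\textbf{Step 2.} We select $t_0$. By conservation of energy for these oscillators, each of $f=\phi_1/\sigma_j$ and $f=\phi_2$ satisfies $|f|+|\dot f|\ge\lambda^{-K}$ and $|\dot f|+|\ddot f|\le\lambda^K$ at all times. By Taylor's formula, every interval of length $\tau\le\frac12\lambda^{-2K}$ contains a point at which $|f|\ge\frac18\lambda^{-K}\tau$. We apply this to $\phi_1$, and then to $\phi_2$ on a much shorter interval around the point obtained. This produces $t_0$ with $|\phi_1\phi_2(t_0)|\ge\lambda^{-K}\sigma_j$. If $K_1$ is large enough, then $\phi_1\phi_2$ is nearly constant on the support of $\hh$, and
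\begin{equation}\label{Overlap}
\Bigl|\int\hh\,\phi_1\phi_2\,dt\Bigr|\ge\lambda^{-K}\sigma_j .
\end{equation}

\textbf{Step 3.} We compute the effect of a transfer flow with $k=k_1+k_2$. By \eqref{Driven} and \eqref{Local},
$$b=-2\varepsilon Hh_t+O(\lambda^K\varepsilon^2),\qquad\g=1+\varepsilon(h_{tt}-|D|h)+O(\lambda^K\varepsilon^2).$$
Since $v^\sharp$ is a free solution, $\omega(d,\Lin v^\sharp)=\int(\g-1)nn^\sharp+b(n\phi^\sharp_\alpha+n^\sharp\phi_\alpha)$. To first order in $\varepsilon$ this involves only the coefficients of $(n,\phi)$ at the nonzero frequencies $\pm k-k_2$. By Lemma \ref{Pairing} and Duhamel's formula, these differ from the coefficients of $(n^0,\phi^0)$ by $O(\lambda^K(|\varepsilon|\sigma_j+\sigma_j^2))$. Using Lemma \ref{Pairing} again, we obtain
\begin{equation}\label{FirstVar}
\omega(d,v^\sharp)(-1)=\omega(d,v^\sharp)(-2)+\varepsilon\mathcal I(h)+O\bigl(\lambda^K(\varepsilon^2\sigma_j+\sigma_j^2)\bigr),
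\end{equation}
where $K$ does not depend on $K_2$, and
$$\mathcal I(h)=\iint(h_{tt}-|D|h)\,n^0n^\sharp-2(Hh_t)(n^0\phi^\sharp_\alpha+n^\sharp\phi^0_\alpha)\,d\alpha\,dt .$$
This expression is linear in $h$. Using $\ddot n_i=-k_in_i$ and $k=k_1+k_2$ we find
\begin{align*}
\mathcal I(\hh e^{-ik\alpha})&=2\pi\lambda\int(\ddot\hh-k\hh)\,n_1n_2+2\dot\hh\,\partial_t(n_1n_2)\,dt\\
&=-2\pi\lambda\int\hh\,(\partial_t^2+k)(n_1n_2)\,dt=-4\pi\lambda k_1k_2\int\hh\,\phi_1\phi_2\,dt .
\end{align*}
By \eqref{Overlap} and $k_i\ge\lambda^{-1}$, either the cosine or the sine gives $|\mathcal I(h)|\ge\lambda^{-K}\sigma_j$. Now fix $K_2$ so large that the error in \eqref{FirstVar} is at most $\frac12|\varepsilon\mathcal I(h)|$. The first term on the right of \eqref{FirstVar} does not depend on $\varepsilon$. So for one of the two signs of $\varepsilon$ we have $|\omega(d,v^\sharp)(-1)|\ge\frac12|\varepsilon\mathcal I(h)|\ge\lambda^{-B}\sigma_j$.

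Finally, $\omega(d,v^\sharp)(-1)$ is a Fourier coefficient of the function $\alpha_0\mapsto\omega(d(-1),v(\cdot-\alpha_0))$. The maximum modulus of this function is therefore at least as large.
\end{proof}

\subsection{One Stage of the Construction}

We now fix $N$ with $\beta N\ge B+10$. A \emph{stage} is a transfer flow on $[-2,-1]$, followed by a wave packet on $[-1,t_1+1]$ translated by some $\alpha_0$. It is a smooth flow which vanishes to infinite order at both ends, together with its pressure. By Proposition \ref{Packet} and \eqref{TransferSize}, it satisfies the first condition of \eqref{Apriori} for large $j$, and
\begin{equation}\label{StageCost}
\|(W_\alpha,Q_\alpha,p_x)\|_{H^3}\le C\e,\quad\|W_\alpha\|_{W^{1,\infty}}\le C\epsilon,\quad\sum_{l\le2}\int\|\partial_t^lp_x\|_{H^2}\,dt\le C\e\log^2\lambda .
\end{equation}

\begin{proposition}\label{Stage}
Let $j$ be large and let $d(-2)$ be $j$-admissible. There is a stage on which the second solution exists and satisfies $\|d\|_5\le\lambda^3\sigma_{j-1}$, and for which the final state $d(t_1+1)$, rescaled to $\T_{\lambda/2}$, is $(j-1)$-admissible.
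\end{proposition}

\begin{proof}
Consider first the packet with $t_1=t_*$. Let $v=v_S$ for $t\ge0$, and extend $v$ to $[-1,0]$ by solving $\Lin v=0$ backward. The coefficients of $\Lin$ have uniformly bounded derivatives and $\g\ge\frac12$. The energies $\int\g|\partial_\alpha^kn'|^2+||D|^{1/2}\partial_\alpha^k\phi'|^2+|\phi'|^2$ then show that on $[-1,0]$ this linear flow is bounded on $H^k\times H^{k+1/2}$ for $k=0,1$, in both time directions. It preserves $\langle n'\rangle$, and $(0,1)$ is a solution. So by Lemma \ref{Mode}, $v(-1)$ satisfies \eqref{TestHyp}.

We apply Lemma \ref{Transfer}, and translate the packet and $v$ by $\alpha_0$. Then $|\omega(d,v)(-1)|\ge\lambda^{-B}\sigma_j$. By Proposition \ref{Energy}(1) the second solution exists up to $t=0$, and for $t\le0$ we have
$$\|d\|_4\le C\lambda\sigma_j<\sigma_{j-1},\qquad\|d\|_5\le C\lambda^3\sigma_j .$$
By \eqref{PacketPlateau}, $\int_0^{t_*}\m\,dt\le C\e\log^2\lambda\le1$. Also $t_*\le\lambda$. Hence Proposition \ref{Energy}(2) and a continuity argument show that, as long as $t\le t_*$ and $\|d\|_4\le\sigma_{j-1}$, the second solution continues and
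\begin{equation}\label{High}
\|d\|_5\le C\lambda^3\sigma_j+C\lambda^2\sigma_{j-1}\le C\lambda^2\sigma_{j-1}.
\end{equation}

Suppose that $\|d\|_4<\sigma_{j-1}$ on all of $[0,t_*]$. We integrate Lemma \ref{Pairing} over $[-1,t_*]$, using \eqref{PairBound}, \eqref{ModeBound} and \eqref{PacketPlateau}. The result is
$$\lambda^{-B}\sigma_j\le C\Bigl(\lambda^2e^{-\frac18\log^2\lambda}+\lambda^{3-\beta N}+\lambda^2\sigma_{j-1}\Bigr)\sigma_{j-1}.$$
Since $\sigma_{j-1}=\frac12\lambda^2\sigma_j$, this is false for large $j$. There is therefore a first time in $[0,t_*]$ at which $\|d\|_4=\sigma_{j-1}$, and we take this time as $t_1$. By Proposition \ref{Energy}(1) and \eqref{High}, on $[t_1,t_1+1]$ we have
$$C^{-1}\sigma_{j-1}\le\|d\|_4\le C\sigma_{j-1},\qquad\|d\|_5\le C\lambda^2\sigma_{j-1}.$$
Rescaling by a factor of two changes only the constants, so the final state is $(j-1)$-admissible when $j$ is large.
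\end{proof}

\section{Nonuniqueness in Eulerian Variables}\label{SecMain}

We now return to $\T=\T_1$, where we represent $\psi$ and $p$ by functions of mean zero.

\begin{theorem}\label{Main}
Let $3/2\le s<13/8$, $0<\gamma<1/4$ and $\epsilon_0>0$ be given. There exist $T\in(0,\epsilon_0)$, a pressure $p\in C^1(\T\times[0,T])$ which is smooth for $t>0$, and two solutions $(\eta,\psi)$, $(\tilde\eta,\tilde\psi)\in C^1(\T\times[0,T])$ of \eqref{Zak} with this pressure, such that the following hold.
\begin{enumerate}
\item Both solutions vanish at $t=0$, and they differ at every $t\in(0,T]$. The first is again at rest at $t=T$.
\item $\sum_{l=0}^2\|\partial_t^lp\|_{L^1([0,T];H^{s+(1-l)/2})}\le\epsilon_0$.
\item Both solutions have norm at most $\epsilon_0$ in $C\bigl([0,T];(H^s\cap C^{1,\gamma})\times H^{s+1/2}\bigr)$, and their slopes belong to $L^q([0,T];C^{1/4})$ for every $1\le q<2$.
\item For both solutions, $|\partial_y\Pi+1|\le\epsilon_0$ on the free surface.
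\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\gamma<\kappa<1/4$ and $0<\beta<\kappa$ so that $\rho:=\frac12(\kappa-\beta)-(s-\frac32)>0$. Let $j_0$ be large.

\textbf{Step 1.} We construct infinitely many stages. For each $j_1>j_0$, start from a $j_1$-admissible state, for instance $\tilde W=0$ and $\tilde R$ a multiple of $e^{-i\alpha}$. Apply Proposition \ref{Stage} successively for $j=j_1,j_1-1,\dots,j_0$.

For fixed $j$, a stage is determined by finitely many discrete choices and by the parameters $t_0,\alpha_0,t_1$. These range over a compact set, and the flow and its pressure depend continuously on them in $C^\infty$. The remainder is bounded in $\|\cdot\|_5$ uniformly in $j_1$, and by \eqref{ZR} its time derivative is bounded in $\|\cdot\|_4$. By the Arzel\`a--Ascoli theorem and a diagonal argument, there is a sequence $j_1\to\infty$ along which, for every $j\ge j_0$, the parameters converge and the remainders converge uniformly in $\|\cdot\|_4$.

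In the limit we have for each $j\ge j_0$ a stage and a second solution with the same pressure. The remainder satisfies $\|d\|_5\le\lambda^3\sigma_{j-1}$, and after rescaling its final state is the initial state of stage $j-1$. The lower bound $\|d\|_4\ge C^{-1}e^{-Ct_*}\lambda^{-1}\sigma_j$, which follows from admissibility and Proposition \ref{Energy}(1), also passes to the limit.

\textbf{Step 2.} We assemble the stages. Rescale stage $j$ to $\T$ by \eqref{Scaling}. Its duration becomes
$$\tau_j\le\lambda^{-1/2}(t_*+3)\le Cj^22^{-(1/2-2\kappa)j}.$$
Let $T_j=\sum_{i\ge j}\tau_i$ and $T=T_{j_0}$, and place stage $j$ on $[T_{j+1},T_j]$. This defines on $(0,T]$ a smooth pressure and two classical solutions. They differ at every time, since $d\ne0$ and the conformal variables normalized by \eqref{Normal} are determined by $(\eta,\psi)$. The first solution is at rest at each $T_j$.

\textbf{Step 3.} We estimate the Eulerian norms. Since $d=O(\lambda^{-\infty})$, the first two bounds of \eqref{StageCost} hold for both solutions. In the units of stage $j$, the chain rule applied to $\eta=y\circ x^{-1}$ and $\psi=\Re Q\circ x^{-1}$ gives
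$$\|(\eta_x,\psi_x)\|_{H^2}\le C\e,\qquad\|\eta_x\|_{W^{1,\infty}}\le C\epsilon .$$
Also $-\partial_y\Pi=x_\alpha\A/J=1+O(\e)$ by \eqref{baA}, and this quantity is invariant under scaling. Now $\|f\|_{\dot H^\tau}\le C\|f_x\|_{H^2}$ for $1\le\tau\le3$. After \eqref{Scaling}, both solutions therefore satisfy on $[T_{j+1},T_j]$
$$\|\eta\|_{H^s}+\|\psi\|_{H^{s+1/2}}\le C\lambda^{s-3/2}\e=C2^{-\rho j},\qquad\|\eta_x\|_{C^\gamma}\le C2^{-(\kappa-\gamma)j}.$$
In the same way the last bound of \eqref{StageCost} gives
$$\sum_{l\le2}\int_{T_{j+1}}^{T_j}\|\partial_t^lp\|_{H^{s+(1-l)/2}}\,dt\le Cj^22^{-\rho j}.$$
Finally,
$$\int_{T_{j+1}}^{T_j}\|\eta_x\|_{C^{1/4}}^q\,dt\le C\tau_j(\epsilon\lambda^{1/4})^q\le Cj^22^{-(2-q)(1/4-\kappa)j}.$$
All of these bounds are summable in $j$. Taking $j_0$ large, and extending the pressure and the solutions by zero at $t=0$, we obtain $T<\epsilon_0$ and (1)-(4).

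It remains to check the $C^1$ regularity at $t=0$. Since $p$ vanishes to infinite order at each $T_j$, the bounds for $l=1,2$ show that $p\to0$ in $H^s$ and $p_t\to0$ in $H^{s-1/2}$ as $t\to0$. Moreover $|p_x|\le C\e$ in stage $j$. The slopes and the surface velocities tend to zero uniformly, and then by \eqref{Zak} so do $\eta_t$ and $\psi_t$. Hence the pressure and both solutions are $C^1$ up to $t=0$, and \eqref{Zak} holds pointwise on $\T\times[0,T]$.
\end{proof}

\end{document}
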